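# Near-Optimal Server Pricing in Every Metric Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** A platform whose customers choose their own vehicle or parking space can steer them only through prices. We study how much extra travel this restriction causes. In the selfish $k$-server problem, the platform posts a surcharge on each server before seeing the next request, and the customer picks a server that minimizes distance plus surcharge. Optimal prices are known on lines and trees. We consider arbitrary metric spaces, and we price each server at a weighted average of its opportunity costs. For online metric matching with $n$ servers, this gives deterministic $12n$-competitive prices, against a lower bound of $2n-1$. For the $k$-server problem, we turn any $\alpha$-competitive randomized dispatch algorithm into deterministic prices with ratio $O(\alpha k\log^3k\log\log k)$. With the recent bound $\alpha=O(\log^2k)$, the ratio is $O(k\log^5k\log\log k)$ in every metric space, against a lower bound of $k$.

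## 1 Introduction

Vehicle-sharing and parking platforms often show customers a map of available resources and let them choose. Customers like nearby resources, and they do not account for the effect of their choice on later arrivals. The waste can be unbounded. If requests alternate between two nearby locations, one vehicle shuttles between them forever, although a single longer move by a second vehicle would end the travel.

Cohen et al. (2015) proposed correcting such choices with dynamic posted prices. Prices are a weak instrument, because they are fixed before the next customer's location is known. One price vector must work for every location at once. On lines and trees, prices nevertheless achieve the best deterministic competitive ratio, $k$ (Cohen et al., 2015, 2019). Those constructions depend on the tree structure. This paper asks whether prices can come close to central dispatch in an arbitrary metric space.

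Our prices share a principle with the driver surge prices of Garg and Nazerzadeh (2019). In a dynamic market, the payment for a trip should reflect its **opportunity cost**, including the continuation value of the state it leaves behind. They compute that value from a Markov model of surge. We have no model of demand, so we measure continuation value against a *plan* for where the fleet should be. The main work is choosing the plan and deciding how much weight each of its parts receives.

### 1.1 Contributions

We first define opportunity-cost prices from a plan and a probability vector on its points. Lemma 1 shows that a selfish choice then costs, in an amortized sense, at most twice the request's distance to any plan point divided by that point's weight.

We next apply these prices to online metric matching, where each server is used once. Theorem 1 gives a deterministic, polynomial-time, $12n$-competitive scheme. The optimal deterministic ratio for posted prices in general metrics is therefore $\Theta(n)$.

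Our main result, Theorem 2, concerns $k$ reusable servers. It converts a randomized dispatch algorithm into deterministic prices and yields the ratio $O(k\log^5k\log\log k)$. Hence, in every metric space with more than $k$ points, the best deterministic pricing ratio is $k$ up to polylogarithmic factors. We do not remove these factors.

To our knowledge, no previously published pricing scheme has a ratio bounded by any function of $k$ on general metrics when $k\ge3$.

### 1.2 Related Work

**Posted prices for servers and parking.** Cohen et al. (2015) introduce both of our models and give $k$-competitive server prices on the line. The closest work to ours is Cohen et al. (2019), which extends this to trees by characterizing the algorithms that prices can implement. For two servers, the competitive balancing rule of Irani and Rubinfeld (1991) already has the form of a price rule. For matching, randomized polylogarithmic prices are known on the line (Arndt et al., 2023), on spiders (Bender et al., 2021), and for a search special case on trees (Bender et al., 2020). Like Arndt et al., we use the matching distance between real and simulated servers as a potential.

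**Central dispatch.** Deterministic $k$-server algorithms have ratio at least $k$ on every space with more than $k$ points (Manasse et al., 1990). The work function algorithm has ratio at most $2k-1$ (Koutsoupias and Papadimitriou, 1995), recently improved to $k$ (Coester et al., 2026). Randomization gives polylogarithmic ratios (Bubeck et al., 2018; OpenAI, 2026). For matching, the optimal deterministic ratio is $2n-1$ (Kalyanasundaram and Pruhs, 1993; Khuller et al., 1994), and our plan is the set of servers left free by their algorithm. Our analysis also sums ball masses across scales, an idea from metric embeddings (Fakcharoenphol et al., 2004; Krauthgamer et al., 2005).

**Opportunity-cost prices.** Like Garg and Nazerzadeh (2019), we price opportunity costs. We draw on the fact that marginal values support optimal assignments (Leonard, 1983). Cohen-Addad et al. (2016) use shortest paths to construct dynamic prices that are robust to tie-breaking when buyers are known in advance. Lemma 1 is a quantitative relative of their construction, for customers who may be far from the anticipated ones.

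**Organization.** Section 2 sets up the two models. Section 3 defines the prices and treats matching. Section 4 treats the $k$-server problem. The appendices contain complete proofs.

## 2 Model, customer choices, and platform objective

### 2.1 Model primitives

Fix a metric space $(\mathcal X,d)$. A *configuration* is a finite multiset of points. For configurations of equal size, $D(A,B)$ is the minimum cost of a perfect matching between them. It satisfies the triangle inequality. For a sequence of configurations, write
$$\operatorname{mov}(A)=\sum_{t=1}^T D(A_{t-1},A_t).$$

Servers start at $S_0$, and requests $r_1,\dots,r_T$ arrive one per round. Let $S_t$ denote the available servers after round $t$.

**Matching model.** There are $n\ge T$ servers. A chosen server is removed.

**Server model.** There are $k\ge2$ servers. A chosen server moves to the request and remains available.

### 2.2 Customer choices

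Before round $t$, a *pricing scheme* posts a price $p(s)$ for each $s\in S_{t-1}$, based on past requests and choices. The customer at $r_t$ chooses a server minimizing $d(r_t,s)+p(s)$. Our bounds hold however ties are broken.

### 2.3 Platform objective and benchmarks

Payments are transfers, so the cost of a scheme is the total distance between requests and their chosen servers. Let OPT be the minimum cost in hindsight. A scheme is *$c$-competitive* if its cost is always at most $c\cdot\mathrm{OPT}+\beta$. Throughout, $\beta$ denotes a constant independent of the request sequence, which may change from line to line.

A deterministic scheme with fixed tie-breaking is a deterministic online algorithm. The lower bounds $k$ and $2n-1$ therefore apply to prices.

We use two results on central dispatch. In both, the algorithm chooses one server per request and moves only that server.

**Fact 1** (Koutsoupias and Papadimitriou, 1995). *For every metric space and initial configuration of $h$ servers, there is a deterministic $(2h-1)$-competitive algorithm.*

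**Fact 2.** *Against request sequences fixed in advance, and from any initial configuration, there is a randomized $k$-server algorithm with expected cost at most $\alpha\cdot\mathrm{OPT}+\beta$, where*

- *$\alpha=O(\log^2k\log|\mathcal X|)$ on finite spaces (Bubeck et al., 2018);*
- *$\alpha=O(\log^2k)$ on every space with more than $k$ points (OpenAI, 2026, Theorem 1.1).*

The second bound is from a preprint. Fact 2 is used only in Corollary 1.

### 2.4 Practical considerations

**Size of prices.** Our prices satisfy $|p(s)-p(s')|\le d(s,s')$. After subtracting the lowest price, every surcharge lies between zero and the diameter of the fleet.

**Computation.** The matching scheme runs in polynomial time. The server scheme uses work functions and the exact distribution of a randomized algorithm, and we make no efficiency claim for it.

## 3 Opportunity-cost pricing

### 3.1 Prices from a plan

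Let $S$ be the available servers, and let the plan $V$ be a configuration of the same size. If future requests were exactly $V$, serving them with distinct servers would cost $D(S,V)$. If the request at $v$ took server $s$, the continuation cost would be $D(S-s,V-v)$.

The platform does not know which plan point the next request will resemble. It therefore chooses a positive probability vector $q$ on the elements of $V$ and posts
$$p(s)=\sum_{v\in V}q_v\,D(S-s,V-v).\tag{1}$$

**Lemma 1.** *Suppose a customer at $r$ chooses $s$ under prices (1). Then, for every $v\in V$,*
$$d(r,s)+D(S-s,V-v)\le D(S,V)+\Big(\frac2{q_v}-1\Big)d(r,v).$$

A customer at a plan point thus always makes an efficient choice. The weight $q_v$ controls how quickly this guarantee decays away from $v$.

### 3.2 Matching model: a linear ratio

**Theorem 1.** *In every metric space, the matching model has a deterministic polynomial-time pricing scheme with cost at most $12n\cdot\mathrm{OPT}$.*

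The plan is the set of servers unused by an optimal matching of past requests. A new request removes one plan point $v$ through an augmenting path. This path can be long for two reasons: the optimum increases, or the path reverses expensive old edges. Before the request arrives, we can already assign each old edge to the only plan point whose paths may use it. We give each plan point extra weight in proportion to the cost of its edges. Appendix A.2 gives the proof.

### 3.3 Why is the server model harder?

Suppose we maintain plans $V_t$ of size $k$ online, with $V_0=S_0$, and use weights $q^{t-1}$ on $V_{t-1}$ in round $t$. If the customer chooses $s$, then for every $v\in V_{t-1}$,
$$D(S_t,V_t)\le D(S_{t-1}-s,V_{t-1}-v)+d(r_t,v)+D(V_{t-1},V_t).$$
Applying Lemma 1 and summing over rounds gives
$$\text{cost}\le\operatorname{mov}(V)+2\sum_{t=1}^T\min_{v\in V_{t-1}}\frac{d(r_t,v)}{q^{t-1}_v}.\tag{2}$$

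Two factors of $k$ threaten this bound. A deterministic plan can miss requests by a total distance of order $k\cdot\mathrm{OPT}$, and some weight is at most $1/k$. To avoid their product, we need a plan whose frequent misses occur at a few places known in advance.

## 4 Near-optimal server pricing

### 4.1 Heavy points and the plan

Fix a randomized $k$-server algorithm started at $S_0$ that moves one server per round, directly to the request. (Any algorithm can be put in this form by postponing its other moves.) Let $M$ be its expected cost on $r_1,\dots,r_T$. Let $\mu_t(x)$ be the expected number of its servers at $x$ after round $t$. This is a deterministic function of $r_1,\dots,r_t$.

Put $L=\lfloor\log_2k\rfloor+1$ and $\Lambda=\ln(8k)$. Let $m_0=0$, and let $m_j=2^{j-1}\le k$ for $1\le j\le L$. The *heavy points* of level $j$ are
$$H^j_t=\Big\{x:\ \mu_t(x)\ge\frac{k}{k+m_j}\Big\}.$$
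For $t\ge1$ we have $r_t\in H^0_t\subseteq H^1_t\subseteq\dots\subseteq H^L_t$.

A set $H^j_t$ can have $k+m_j$ points, so a plan may have to omit $m_j$ of them. One plan can meet this limit at all levels at once.

**Lemma 2.** *There is a deterministic online sequence of size-$k$ configurations $V_t$, with $V_0=S_0$, such that at most $m_j$ points of $H^j_t$ are missing from $V_t$, for all $j$ and $t$. Moreover,*
$$\operatorname{mov}(V)\le 8(2L+1)kM+\beta.$$

The heavy points also predict the next request well, and the guarantee improves with the level.

**Lemma 3.** *For $1\le j\le L$,*
$$\sum_{t=1}^T d(r_t,H^j_{t-1})\le O(\Lambda\log\Lambda)\Big(\frac{k}{m_j}+\Lambda\Big)M+\beta.$$

### 4.2 Prices in the server model

After round $t$, we assign weights to the plan of Lemma 2 as follows.

1. Give each element of $V_t$ weight $\frac1{(L+1)k}$.
2. For each $j\ge1$ and each point of $H^j_t$ missing from $V_t$, add $\frac1{(L+1)m_j}$ to a nearest element of $V_t$.
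3. The total is at most one by Lemma 2. Scale the weights up to sum to one.

We then post the prices (1) for the next round.

**Theorem 2.** *If the randomized algorithm is $\alpha$-competitive, then this deterministic pricing scheme is $O(\alpha k\Lambda^3\log\Lambda)$-competitive. The implied constant is absolute.*

**Corollary 1.** *In every metric space with more than $k$ points, the optimal competitive ratio of deterministic posted prices lies between $k$ and $O(k\Lambda^5\log\Lambda)$.*

This follows from Theorem 2 and the second bound in Fact 2. The first bound alone gives $O(k\Lambda^5\log\Lambda\log|\mathcal X|)$ on finite spaces.

### 4.3 Proof sketch of Theorem 2

Consider a request far from the plan, and let $j$ be the last level whose heavy points are also far from it. Typically the request is then near one of the at most $m_{j+1}$ omitted points of the next level. That point has placed weight on a suitable plan point, so (2) magnifies the distance by about $m_{j+1}$. By Lemma 3, such distances total about $kM/m_j$. Each level therefore contributes about $kM$, up to logarithms.

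For Lemma 2, we cover level $j$ with $k+m_j$ simulated servers and fit the plan into these covers one after another.

For Lemma 3, we view requests as markers that are inserted and later removed. Removals are cheap, because a point stops being heavy only when probability mass moves away from it. A geometric lemma in Appendix B.3 then bounds insertions by removals.

## 5 Conclusion

In the worst case over metric spaces, deterministic posted prices lose only a constant factor against deterministic dispatch for matching. For $k$ servers, they lose at most a polylogarithmic factor in every metric space. Both results use the same opportunity-cost formula and differ in the plan and the weights.

We leave open whether server prices can achieve ratio $O(k)$, and whether randomized prices can achieve polylogarithmic ratios in general metrics.

## References

- S. Arndt, J. Ascher, K. Pruhs (2023). An $O(\log n)$-competitive posted-price algorithm for online matching on the line. arXiv:2310.12394.
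- M. Bender, J. Gilbert, A. Krishnan, K. Pruhs (2020). Competitively pricing parking in a tree. arXiv:2007.07294.
- M. Bender, J. Gilbert, K. Pruhs (2021). A poly-log competitive posted-price algorithm for online metrical matching on a spider. *FCT*.
- S. Bubeck, M. B. Cohen, J. R. Lee, Y. T. Lee, A. Mądry (2018). $k$-server via multiscale entropic regularization. *STOC*.
- C. Coester, E. Koutsoupias, M. Zbysiński (2026). The $k$-server conjecture is true. arXiv:2609.15979.
- I. R. Cohen, A. Eden, A. Fiat, Ł. Jeż (2015). Pricing online decisions: Beyond auctions. *SODA*.
- I. R. Cohen, A. Eden, A. Fiat, Ł. Jeż (2019). Dynamic pricing of servers on trees. *APPROX*.
- V. Cohen-Addad, A. Eden, M. Feldman, A. Fiat (2016). The invisible hand of dynamic market pricing. *EC*.
- J. Fakcharoenphol, S. Rao, K. Talwar (2004). A tight bound on approximating arbitrary metrics by tree metrics. *JCSS*.
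- N. Garg, H. Nazerzadeh (2019). Driver surge pricing. arXiv:1905.07544.
- S. Irani, R. Rubinfeld (1991). A competitive 2-server algorithm. *Information Processing Letters*.
- B. Kalyanasundaram, K. Pruhs (1993). Online weighted matching. *Journal of Algorithms*.
- S. Khuller, S. Mitchell, V. Vazirani (1994). On-line algorithms for weighted bipartite matching and stable marriages. *Theoretical Computer Science*.
- E. Koutsoupias, C. Papadimitriou (1995). On the $k$-server conjecture. *JACM*.
- R. Krauthgamer, J. R. Lee, M. Mendel, A. Naor (2005). Measured descent: A new embedding method for finite metrics. *GAFA*.
- H. Leonard (1983). Elicitation of honest preferences for the assignment of individuals to positions. *Journal of Political Economy*.
- M. Manasse, L. McGeoch, D. Sleator (1990). Competitive algorithms for server problems. *Journal of Algorithms*.
- OpenAI (2026). Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, github.com/openai/math.

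## Appendix A. Proofs of pricing and matching results

### A.1 Proof of Lemma 1

Index $S$ and $V$ so that the pairs $(v_i,s_i)$ form an optimal matching. On the complete directed graph of indices, give arc $i\to j$ the length
$$\ell(i,j)=d(v_i,s_j)-d(v_i,s_i).$$
By optimality, there is no negative cycle. Let $\delta$ denote shortest-path distance, with $\delta(i,i)=0$.

A perfect matching between $V-v_a$ and $S-s_b$ corresponds to a simple path from $b$ to $a$, together with disjoint cycles covering the other indices. The path is empty if $a=b$, and loops count as cycles. The matching's cost is $\sum_{i\ne a}d(v_i,s_i)$ plus the total arc length. Since cycles have nonnegative length and loops have length zero,
$$D(S-s_b,V-v_a)=D(S,V)-d(v_a,s_a)+\delta(b,a).\tag{3}$$
Thus $p(s_b)=\sum_aq_a\delta(b,a)$, up to a constant independent of $b$.

Let $v=v_i$ and $s=s_j$. Put
$$x=d(r,v_i),\qquad y=d(v_i,s_j)-d(r,s_j)\le x,\qquad g=\ell(i,j)+\delta(j,i).$$
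The customer weakly prefers $s_j$ to $s_i$, so
$$\ell(i,j)+p(s_j)-p(s_i)\le\ell(i,j)+d(r,s_i)-d(r,s_j)\le x+y.$$
The left side equals $\sum_aq_a[\ell(i,j)+\delta(j,a)-\delta(i,a)]$. Every bracket is nonnegative, and the one with $a=i$ equals $g$. Hence $g\le(x+y)/q_i$. By (3),
$$d(r,s_j)+D(S-s_j,V-v_i)-D(S,V)=g-y\le\frac{x}{q_i}+\Big(\frac1{q_i}-1\Big)y\le\Big(\frac2{q_i}-1\Big)x.\qquad\blacksquare$$

### A.2 Proof of Theorem 1

Let $\mathrm{OPT}_t$ be the optimal cost for the first $t$ requests, and let $\Delta_t=\mathrm{OPT}_t-\mathrm{OPT}_{t-1}\ge0$. We maintain an optimal matching of those requests into $S_0$. Its unused servers form $V_t$.

**Step 1: weights.** Before round $t$, let $\rho_x$ be the request assigned to a used server $x$ in this matching. For each used $x$ and each other server $y$, create an arc $x\to y$ of length $d(\rho_x,y)-d(\rho_x,x)$. There is no negative cycle, so we can fix a forest of shortest paths into the set $V_{t-1}$.

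For $v\in V_{t-1}$, let $B_v$ be the sum of $d(\rho_x,x)$ over the used servers in the tree of $v$. Then $\sum_vB_v=\mathrm{OPT}_{t-1}$. Post prices (1) with
$$q_v=\frac1{2|V_{t-1}|}+\frac{B_v}{2\,\mathrm{OPT}_{t-1}},$$
or with equal weights if $\mathrm{OPT}_{t-1}=0$.

**Step 2: updating the plan.** On seeing $r_t$, choose a server $x$ that minimizes $d(r_t,x)$ plus the length of the forest path from $x$. Let $v$ be the end of this path. Augment along it, so that $V_t=V_{t-1}-v$.

The new matching is optimal. To see this, take the symmetric difference of the old matching and any optimal new one. It contains an augmenting path from $r_t$ to $V_{t-1}$. Its other components have nonnegative net cost, by optimality of the old matching. So a cheapest augmenting path has net cost $\Delta_t$.

The total metric length of our path is its net cost plus twice the cost of the old edges on it. Therefore
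$$d(r_t,v)\le\Delta_t+2B_v,\qquad\text{and so}\qquad\frac{d(r_t,v)}{q_v}\le2n\Delta_t+4\,\mathrm{OPT}_{t-1}.$$

**Step 3: summing.** By Lemma 1, the cost of round $t$ is at most
$$D(S_{t-1},V_{t-1})-D(S_t,V_t)+4n\Delta_t+8\,\mathrm{OPT}.$$
We have $D(S_0,V_0)=0$ and $T\le n$, so the total is at most $12n\cdot\mathrm{OPT}$. All steps are matching or shortest-path computations. $\blacksquare$

## Appendix B. Proofs of server model results

Section B.1 covers the heavy points with extra servers, and Section B.2 builds the plan. Section B.3 proves the geometric lemma, which Section B.4 applies. Section B.5 combines the pieces.

### B.1 Covering the heavy points

Let $h_j=k+m_j\le2k$. Let $A^j_0$ consist of $S_0$ and $m_j$ extra copies of one of its points. It contains $H^j_0$.

**Lemma 4.** *Fix $0\le j\le L$. There are sequences $O_t$ and $A^j_t$ of size-$h_j$ configurations, both starting at $A^j_0$ and containing $H^j_t$ for every $t$, such that:*

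1. *$\operatorname{mov}(O)\le2M+\beta$, where $O$ may depend on the whole input;*
2. *$\operatorname{mov}(A^j)\le8kM+\beta$, where $A^j$ is deterministic and online.*

*Proof.* Let $F$ be the finite set of initial and requested points. Form a network with layers $0,\dots,T$, each a copy of $F$. Arcs between consecutive layers cost the corresponding distance. Layer $0$ has supplies $A^j_0$, and layer $T$ drains to a common sink. Require at least one unit to pass through each point of $H^j_t$ in layer $t$.

There is a feasible fractional flow with amounts $(h_j/k)\mu_t$ in each layer $t\ge1$. It first rearranges $A^j_0$ into $(h_j/k)\mu_0$ and then follows the randomized algorithm's expected moves, scaled by $h_j/k$. Its cost is at most $2M+k\operatorname{diam}(S_0)$. Supplies and lower bounds are integers, so some integral flow is no more expensive. This gives $O$.

For the second part, simulate the algorithm of Fact 1 with $h_j$ servers. In round $t$, feed it uncovered points of $H^j_t$ until none remains, and call the result $A^j_t$. The sequence $O$ serves all fed requests. So, at every stage, the simulated cost is at most
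$$(2h_j-1)(2M+\beta)+\beta\le8kM+\beta.$$
Each fed request costs at least the smallest positive distance in $F$. Hence every round terminates. $\blacksquare$

### B.2 Proof of Lemma 2

Set $V^0=A^0$. For $j=1,\dots,L$, we construct size-$k$ sub-multisets $V^j_t\subseteq A^j_t$, starting from $V^j_0=S_0$. In round $t$, we update $V^j$ in two stages.

1. Move its elements along an optimal matching from $A^j_{t-1}$ to $A^j_t$.
2. While some point $x$ lies in both $V^{j-1}_t$ and $A^j_t$ but not in $V^j$, take an optimal matching between $V^j$ and $V^{j-1}_t$. Move the partner of a copy of $x$ to $x$.

Stage 2 preserves $V^j\subseteq A^j_t$. Each of its moves has positive length and reduces $D(V^j,V^{j-1}_t)$ by at least that length. It terminates because $A^j_t$ has finitely many sub-multisets.

The stage 1 moves cost at most $\operatorname{mov}(A^j)$ in total. The potential $D(V^j,V^{j-1})$ starts at zero, and it increases only through stage 1 and the movement of $V^{j-1}$. Hence
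$$\operatorname{mov}(V^j)\le\operatorname{mov}(V^{j-1})+2\operatorname{mov}(A^j).$$
Set $V=V^L$. The movement bound follows from Lemma 4.

Now fix a level $i$. Both $H^i_t$ and $V^i_t$ are contained in $A^i_t$, so at most $h_i-k=m_i$ points of $H^i_t$ are missing from $V^i_t$. For $j>i$, we have $H^i_t\subseteq H^j_t\subseteq A^j_t$. By stage 2, every point of $H^i_t$ in $V^{j-1}_t$ is then also in $V^j_t$. So later levels omit no further points of $H^i_t$. $\blacksquare$

### B.3 Insertions and removals on moving points

Consider $n\ge2$ *particles* and a finite collection of stationary *markers* in a metric space. We perform finitely many operations. Each moves one particle, inserts one marker, or removes one marker. At all times there is at least one marker, and every marker is at the position of a particle that is not currently moving.

The *length* of an insertion or removal is the distance from its marker to the nearest other marker. Let $I$ and $R$ be the total insertion and removal lengths. Let $P$ be the total particle movement, and let $\Delta$ be the diameter of the initial particle positions.

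**Lemma 5.** *With $\lambda=\ln(2n)$,*
$$I\le O(\lambda\log(2\lambda))\,(R+\lambda P+n\Delta).$$

*Proof.* Embed the finitely many relevant points isometrically in a finite-dimensional normed space, such as $\ell_\infty$. Let particles move along straight segments. With each removal, associate the segment from its marker to a nearest other marker.

The particle trajectories, joined at their starting points, form a connected graph of length at most $P+n\Delta$. Every insertion thus has length at most $P+n\Delta$. Also, the final markers have a spanning tree of length at most $2(P+n\Delta)$. We append removals of leaves of this tree until one marker remains. The total removal length becomes
$$R'\le R+2(P+n\Delta).$$

**Step 1: a local average.** Let the particles be at $o_1,\dots,o_n$. For a scale $s>0$ and a point $x$, put
$$d_l=\|x-o_l\|,\qquad e_l=\exp(-\lambda d_l/s),\qquad\kappa_l=\Big(e_l-\frac1{2n}\Big)^+,$$
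and define
$$E_s(x)=\frac12+\sum_le_l,\qquad y_s(x)=\frac{x+\sum_l\kappa_lo_l}{1+\sum_l\kappa_l}.$$
We call $y=y_s(x)$ the *shadow* of $x$. Note that $\kappa_l=0$ when $d_l\ge s$, and that $1+\sum_l\kappa_l\ge E_s(x)$. Consequently,
$$\|y-x\|\le\min\Big\{s,\ \frac{\sum_le_ld_l}{E_s(x)}\Big\}.\tag{4}$$

When $x$ or a particle moves along a segment, the shadow moves along a Lipschitz curve. Almost everywhere,
$$\Big(1+\sum_l\kappa_l\Big)\dot y=\dot x+\sum_l\kappa_l\dot o_l+\sum_l\dot\kappa_l(o_l-y),\qquad|\dot\kappa_l|\le\frac\lambda s\,e_l\,\|\dot x-\dot o_l\|.$$

Suppose only $x$ moves, at unit speed. Using $\|o_l-y\|\le d_l+\|y-x\|$, (4), and $\sum_le_l\le E_s(x)$, we get
$$\|\dot y\|\le\frac1{E_s(x)}+\frac{2\lambda}{s}\cdot\frac{\sum_le_ld_l}{E_s(x)}=\frac1{E_s(x)}+2s\,\partial_s\ln E_s(x).\tag{5}$$

Suppose instead that only $o_l$ moves, at unit speed. Then $\dot y=0$ almost everywhere on the set where $d_l\ge s$. Where $d_l<s$, we have $\|o_l-y\|\le2s$. The triangle inequality gives $E_s(x)\ge e_lE_s(o_l)$, so
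$$\|\dot y\|\le\frac{(1+2\lambda)e_l}{E_s(x)}\le\frac{1+2\lambda}{E_s(o_l)}.\tag{6}$$

**Step 2: summing over scales.** Since $\frac12\le E_s(x)\le n+\frac12$,
$$\int_0^\infty\partial_s\ln E_s(x)\,ds\le\ln(2n+1).\tag{7}$$

Let $C(x)$ be the set of scales $s$ such that some particle is at distance between $s$ and $14s$ from $x$. We claim that
$$\int_{C(x)}\frac{ds}{sE_s(x)}\le J:=\ln(14\lambda)\sum_{b=0}^{n-1}\frac1{1/2+b/e}=O(\lambda\log(2\lambda)).\tag{8}$$

Order the distances as $d_1\le\dots\le d_n$. For $s\in C(x)$, let $b$ count those that are at most $s/\lambda$. Then $E_s(x)\ge1/2+b/e$. Since $\lambda>1$, the particle witnessing $s\in C(x)$ is not among these $b$. Hence $b<n$ and $s/\lambda<d_{b+1}\le14s$. So the scales with a given $b$ lie in $[d_{b+1}/14,\ \lambda d_{b+1})$, which proves (8).

**Step 3: tokens at one scale.** Fix $s$. Every insertion of length at least $12s$ creates a *token* on the new marker. Tokens follow two rules.

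- When a token's marker is removed, the token retires if the removal has length greater than $s$. Otherwise it slides along the removal segment and attaches to the marker at the other end.
- Each token has a meter, initially zero. Whenever some particle is at distance between $4s$ and $13s$ from the token, the meter accumulates the arc length traveled by the token's shadow. The token retires when its meter reaches $s$.

A live token is always within $s$ of a particle.

We claim that two live tokens are always more than $5s$ apart. When the younger is created, they are at least $12s$ apart, so by (4) their shadows are at least $10s$ apart. Whenever the distance between the shadows lies in $[7s,10s]$, the distance between the tokens lies in $[5s,12s]$. Each token then has a particle at distance in $[4s,13s]$, namely one near the other token, so both meters run.

Reducing the distance between the shadows from $10s$ to $7s$ would therefore add at least $3s$ to the two meters. This is impossible while both tokens are live. The shadows stay more than $7s$ apart, and (4) gives the claim.

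In particular, a marker carries at most one live token, and a particle is within $s$ of at most one live token.

**Step 4: counting tokens.** Let $c(s)$ be the number of tokens created, and let $Z(s)$ be the sum of their final meter readings. At most one token is live at the end. Hence
$$c(s)\le\mathbf 1[c(s)>0]+\#\{\text{removals longer than }s\}+\frac{Z(s)}s.$$
By Step 3, at most one live shadow moves at almost every moment. If a particle $o$ is within $s$ of a token whose meter runs, then some particle is at distance in $[3s,14s]$ from $o$, so $s\in C(o)$. Inequalities (5) and (6) now give
$$Z(s)\le\int_{\text{removal segments}}\Big(\frac{\mathbf 1[s\in C(x)]}{E_s(x)}+2s\,\partial_s\ln E_s(x)\Big)+\int_{\text{particle segments}}\frac{(1+2\lambda)\mathbf 1[s\in C(o)]}{E_s(o)}.$$
These integrals are with respect to arc length, using the particle positions at the corresponding moment. The segments do not depend on $s$, and the integrands are nonnegative.

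Finally, $I=12\int_0^\infty c(s)\,ds$. Exchanging the order of integration and applying (7) and (8),
$$I\le(P+n\Delta)+12R'\big(1+J+2\ln(2n+1)\big)+12(1+2\lambda)JP.$$
Substituting the bounds on $R'$ and $J$ proves the lemma. $\blacksquare$

### B.4 Proof of Lemma 3

Fix $j\ge1$, and put $\varepsilon=m_j/h_j$. We treat the initial positions as requests $r_\tau$ with $1-k\le\tau\le0$, each served by its own server. For every $\tau$, let $\nu(\tau)$ be the next round in which the randomized algorithm uses the server that served $r_\tau$. Set $\nu(\tau)=\infty$ if there is none. Every move goes from some $r_\tau$ to $r_{\nu(\tau)}$, so
$$M=\sum_\tau\mathbb E\big[d(r_\tau,r_{\nu(\tau)});\ \nu(\tau)\le T\big].$$

**Removal times.** If $\Pr[\nu(\tau)\le T]\le\varepsilon$, put $\sigma(\tau)=\infty$. Otherwise, let $\theta$ be the first round with $\Pr[\nu(\tau)\le\theta]>\varepsilon$. Let $\sigma(\tau)$ be a round in $(\max\{\tau,0\},\theta]$ whose request is closest to $r_\tau$. These times use the future, but they appear only in the analysis.

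When $\sigma(\tau)$ is finite, the term for $\tau$ in the sum above is at least $\varepsilon\,d(r_\tau,r_{\sigma(\tau)})$. Therefore
$$\sum_{\tau:\,\sigma(\tau)<\infty}d(r_\tau,r_{\sigma(\tau)})\le\frac M\varepsilon\le\frac{2kM}{m_j}.\tag{9}$$

**Markers.** After round $t\ge0$, keep one marker at $r_\tau$ for each $\tau\le t<\sigma(\tau)$. For such $\tau$,
$$\mu_t(r_\tau)\ge\Pr[\nu(\tau)>t]\ge1-\varepsilon=k/h_j.$$
So every marker lies in $H^j_t$.

**Particles.** Take two copies of the sequence $O$ from Lemma 4. Together they give $2h_j\le4k$ particles. Carry out round $t$ in this order:

1. Move the first copy from $O_{t-1}$ to $O_t$, one particle at a time, along an optimal matching.
2. Insert the marker at $r_t$.
3. Remove the markers with $\sigma(\tau)=t$.
4. Move the second copy in the same way as the first.

Old markers rest on the second copy during steps 1–3. The new marker and the surviving markers rest on the first copy during steps 2–4. Thus Lemma 5 applies, with $\lambda\le\Lambda$ and $P\le4M+\beta$.

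The marker at $r_t$ is present throughout step 3, so (9) gives $R\le2kM/m_j$. The insertion in round $t$ has length at least $d(r_t,H^j_{t-1})$, because all older markers lie in $H^j_{t-1}$. Lemma 5 now gives the stated bound. $\blacksquare$

### B.5 Proof of Theorem 2

Fix a round and omit time indices. We claim that, for every point $r$,
$$\min_{v\in V}\frac{d(r,v)}{q_v}\le2(L+1)\,d(r,V)+4(L+1)\sum_{j=1}^L2^j\,d(r,H^j).\tag{10}$$

Let $a=d(r,V)$, and assume $a>0$. Since $m_0=0$, we have $H^0\subseteq V$ and so $d(r,H^0)\ge a$. Let $j$ be the largest level with $d(r,H^j)\ge a/2$.

**Case 1: $j=L$.** An element $v$ of $V$ nearest to $r$ has weight at least $1/((L+1)k)$. Since $k<2^L$,
$$\frac{d(r,v)}{q_v}\le(L+1)ka\le2(L+1)2^Ld(r,H^L).$$

**Case 2: $j<L$.** Some $u\in H^{j+1}$ has $d(r,u)<a/2$, so $u$ is missing from $V$. Let $v$ be the element that received weight from $u$. Then $d(u,v)=d(u,V)\le3a/2$, and so $d(r,v)\le2a$. Also $q_v\ge1/((L+1)2^j)$, because $m_{j+1}=2^j$. Hence
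$$\frac{d(r,v)}{q_v}\le2(L+1)2^ja.$$
For $j=0$, this is the first term of (10). For $j\ge1$, use $a\le2d(r,H^j)$. This proves (10).

Since $r_t\in H^0_t\subseteq V_t$, we have $\sum_td(r_t,V_{t-1})\le\operatorname{mov}(V)$. Substituting (10) into (2),
$$\text{cost}\le(4L+5)\operatorname{mov}(V)+8(L+1)\sum_{j=1}^L2^j\sum_{t=1}^Td(r_t,H^j_{t-1}).$$
By Lemma 2, the first term is $O(k\Lambda^2)M+\beta$. For the second, use Lemma 3 with $2^j=2m_j$ and $\sum_jm_j\le2k$. It is at most
$$O(\Lambda^2\log\Lambda)\sum_{j=1}^L(k+m_j\Lambda)\,M+\beta=O(k\Lambda^3\log\Lambda)\,M+\beta.$$
Finally, $M\le\alpha\cdot\mathrm{OPT}+\beta$ on every request sequence. $\blacksquare$
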